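\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\IC}{\mathbb C}
\newcommand{\IP}{\mathbb P}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sing}{Sing}

\title[Deformation types of irreducible symplectic varieties]{Terminalizations of relative Prym varieties and the number of deformation types of irreducible symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

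\begin{document}

\begin{abstract}
We prove that, for every large $n$, there are at least $cn^9$ deformation types of $\IQ$-factorial terminal irreducible symplectic varieties of dimension $2n$ with simply connected regular locus, where $c>0$ is an absolute constant. The examples are pairwise non-homeomorphic, they carry Lagrangian fibrations over $\IP^n$, and their singular loci have codimension at least $c\sqrt n$. They are terminalizations of universal quasi-\'etale covers of relative Prym varieties. To tell them apart, we show that their largest singular strata determine, up to bounded ambiguity, the linear system used in the construction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Irreducible symplectic varieties}
After a quasi-\'etale cover, a projective klt variety with numerically trivial canonical class splits into abelian, Calabi--Yau and irreducible symplectic factors \cite{HP}. Irreducible symplectic varieties, or IHS varieties, are believed to form finitely many deformation types in each dimension. This is known for the $\IQ$-factorial terminal ones that deform to a Lagrangian fibration \cite{EFGMS}. Since the proof of the SYZ conjecture \cite{EM,OAI}, it is also known for the smooth ones with $b_2\ge5$. The present paper asks how many types there are.

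Three constructions supply the examples in the literature.
\begin{itemize}
\item \emph{Terminalizations of symplectic quotients.} Menet \cite{Men} studied those arising from powers of K3 surfaces, called Fujiki varieties. Bertini, Grossi, Mauri and Mazzon \cite{BGMM} classified those arising from induced automorphisms of Hilbert schemes and generalized Kummer varieties. They found at least eight new types of fourfolds, and showed that these quotients are already terminal above dimension $6$. Further examples, all of dimension at most $20$, are in \cite{Maz,DKPW,Car}.
\item \emph{Moduli spaces of sheaves on K3 or abelian surfaces.} In dimension $2n$, these give one type for each way of writing $n=m^2k\pm1$ with $m,k\ge1$; see \cite{PR}.
\item \emph{Compactified Lagrangian fibrations.} The largest supply consists of the relative Prym varieties, introduced in \cite{MT} and developed in \cite{ASF,SS}. Brakkee, Camere, Grossi, Pertusi, Sacc\`a and Viktorova \cite{BCG} used them to produce IHS varieties in infinitely many dimensions. They expected their examples to be new, and left the topological invariants open.
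\end{itemize}

\subsection{Criteria for the count}
Quasi-\'etale quotients and crepant contractions of a single variety would inflate any count. We discard them, adopting the criteria of \cite[Section~4]{BGMM}.

\begin{definition}
Let $\mathcal N(n)$, possibly infinite, be the number of deformation types of projective $\IQ$-factorial terminal IHS varieties of dimension $2n$ with simply connected regular locus.
\end{definition}

To our knowledge, it was not known that $\mathcal N(n)$ tends to infinity, or that it exceeds $n^\delta$ infinitely often for some $\delta>0$.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that $\mathcal N(n)\ge cn^9$ for all sufficiently large $n$.
\end{theorem}

This is the case $b=4$ of a more precise statement.

\begin{theorem}[\textit{cf.} Section~\ref{sec:types}]\label{thm:precise}
Let $4\le b\le17$ be an integer. There is a $c>0$ with the following property. For every sufficiently large $n$, there are at least $cn^{(22-b)/2}$ projective $\IQ$-factorial terminal IHS varieties $Y$ of dimension $2n$, no two of them homeomorphic or deformation equivalent, such that
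\begin{enumerate}
\item $\pi_1(Y^{\reg})=1$ and $b_2(Y)\ge b$,
\item $Y$ has a Lagrangian fibration onto $\IP^n$ with a section,
\item the singular locus of $Y$ has codimension at least $c\sqrt n$.
\end{enumerate}
\end{theorem}

In particular, the finite set of \cite{EFGMS} has at least $cn^9$ elements. The bound survives if one requires smoothness in any fixed codimension, although only two smooth types are known in each large dimension.

The varieties come from a K3 double cover $S\to T$ of a rational surface. Each very ample class $C$ on $T$ defines a relative Prym variety $P_C\to|C|$. We let $Y_C$ be a projective $\IQ$-factorial terminalization of its universal quasi-\'etale cover. Our main geometric result is that the topology of $Y_C$ nearly determines $C$.

\begin{theorem}[\textit{cf.} Proposition~\ref{prop:fibres}]\label{thm:fibres}
Let $\cK\subset\Pic(T)_\IR$ be a closed cone whose nonzero elements are ample. After removing finitely many classes from $\cK\cap\Pic(T)$, the maps sending $C$ to the homeomorphism type and to the deformation type of $Y_C$ have fibers of bounded cardinality.
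\end{theorem}

The proof compares two facts about the symplectic leaves of $Y_C$ of codimension $O(\sqrt n)$, where $2n=\dim Y_C$. First, only a bounded number of codimensions occur in this range. Second, for each fixed very ample class $A$, the codimension $4A\cdot(C-2A)$ does occur. Letting $A$ run through a basis of $\Pic(T)_\IQ$ leaves boundedly many possibilities for $C$. The exponent $9$ then comes from counting integral points on a quadric in a lattice of rank $20$, the largest possible Picard number of $T$.

Singularities are used to separate deformation types in \cite{Men,BGMM}. The construction of $P_C$ is that of \cite{MT,ASF,BCG}, and the quotient singularities that we exploit were first found, in special cases, in \cite{MT,ASF}. What is new is the control of all leaves of small codimension, uniformly in $C$, and of their behavior in the passage from $P_C$ to $Y_C$.

\subsection{Comparison with other constructions}
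The table records the number of deformation types in dimension $2n$, for large $n$.

\begin{center}
\begin{tabular}{l|c}
Construction & Number of types\\ \hline
Nontrivial terminalizations of induced quotients \cite{BGMM} & $0$\\
Fujiki varieties \cite{Men} & $O(1)$\\
Moduli spaces of sheaves \cite{PR} & $n^{o(1)}$\\
Present paper & at least $cn^9$
\end{tabular}
\end{center}

We do not compute our constants, so the results say nothing in any given small dimension. Two questions remain.
\begin{enumerate}
\item \emph{Is $\mathcal N(n)$ bounded by a polynomial in $n$, and if so, of which degree?}
\item \emph{Does the count stay bounded if only quotient singularities are allowed?}
\end{enumerate}

\subsection{General results on terminalizations}
We never describe the terminalization explicitly. This is possible because of the following general fact, whose proof adapts an argument of Kaledin.

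\begin{proposition}[\textit{cf.} Proposition~\ref{prop:leaves}]
Let $Y$ be a projective terminalization of a quasi-\'etale cover of a symplectic variety $X$. Every symplectic leaf of $Y$ has the dimension of some symplectic leaf of $X$.
\end{proposition}

\subsection{Outline}
\begin{itemize}
\item Section~\ref{sec:general} contains the general results and defines the invariant that separates our examples.
\item Section~\ref{sec:prym} recalls the construction of $P_C$.
\item Section~\ref{sec:leaves} bounds the number of small codimensions of leaves.
\item Section~\ref{sec:sing} describes the singularities over certain reducible curves.
\item Section~\ref{sec:pi} constructs $Y_C$ and shows that enough of these singularities persist on it.
\item Section~\ref{sec:types} counts the deformation types.
\end{itemize}

\section{Notation}\label{sec:notation}

\begin{itemize}
\item We work over $\IC$. The K3 surface $S$ carries an antisymplectic involution $\iota$ that acts trivially on $\Pic(S)$ and has a nonempty fixed curve $R$. The quotient $\pi\colon S\to T$ is a double cover of a smooth rational surface, branched along a smooth curve $B\in|-2K_T|$, and $R\sim-\pi^*K_T$.
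\item The common Picard number of $S$ and $T$ is $\rho$. By Nikulin's classification \cite{Nik}, every value $1\le\rho\le20$ occurs; see also \cite[Section~2.1]{BCG}.
\item For an ample class $C$ on $T$, we set
\[
n=n(C)=\tfrac12(C^2-K_T\cdot C),\qquad D=\pi^*C,\qquad N=\sqrt{D^2}.
\]
Thus $4n=N^2+D\cdot R$. If $C$ is very ample, then $|C|\simeq\IP^n$ by Riemann--Roch on a smooth member, since $-K_T\cdot C>0$. We identify $|C|$ with $\pi^*|C|$, a connected component of the fixed locus of $\iota$ on $|D|$.
\item We fix a closed cone $\cK\subset\Pic(T)_\IR$ whose nonzero elements are ample. A statement holds for \emph{large $C$} if it holds for all but finitely many $C\in\cK\cap\Pic(T)$. For example, given $A\in\Pic(T)$, the class $C-A$ is very ample for large $C$. Also, $\sqrt n\le N\le2\sqrt n$ for large $C$. Constants, including those implicit in $O(1)$, never depend on $C$.
\item For $2\le j\le n$, we write $V_j=\IC^{2n-2j}\times(\IC^{2j}/\pm1)$.
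\end{itemize}

\section{Symplectic varieties and terminalizations}\label{sec:general}

\subsection{Symplectic leaves}
A normal variety $X$ is \emph{symplectic} if $X^{\reg}$ has a symplectic form that extends to a resolution. The extension is automatic when $\Sing X$ has codimension at least $4$ \cite{Fle}, and $X$ is then terminal \cite{Nam01}. A projective symplectic variety is \emph{IHS} if the symplectic form generates the algebra of reflexive forms on each quasi-\'etale cover. Deformations are taken to be locally trivial. For projective $\IQ$-factorial terminal symplectic varieties, all small flat deformations are of this kind \cite{Nam06}.

By \cite[Theorem~2.3]{Kal}, a symplectic variety $X$ has a finite stratification into smooth connected symplectic \emph{leaves}, whose closures are precisely the integral Poisson subvarieties of $X$. The leaves are the connected components of $X_i\setminus X_{i+1}$, where $X_0=X$ and $X_{i+1}=\Sing X_i$. Hence every local holomorphic vector field is tangent to them. Hamiltonian vector fields span their tangent spaces, so the analytic germ of $X$ is constant along each leaf.

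\begin{definition}
Let $X$ be a symplectic variety of dimension $2n$.
\begin{itemize}
\item $I(X)$ is the set of $j\ge0$ such that $X$ has a leaf of codimension $2j$.
\item $J(X)$ is the set of $j\ge2$ such that some Euclidean open subset of $X$ is homeomorphic to an open neighborhood of the origin in $V_j$.
\end{itemize}
\end{definition}

The set $J(X)$ is invariant under homeomorphisms and under proper locally trivial deformations.

\begin{lemma}\label{lem:JI}
We have $J(X)\subseteq I(X)$.
\end{lemma}

\begin{proof}
The locus where $X$ is not a topological manifold is a union of leaves. In $V_j$ this locus is $\IC^{2n-2j}\times\{0\}$, because the homology of $\IR\IP^{4j-1}$ has torsion. If $j\in J(X)$, we thus find an open set in which a finite union of leaves has topological dimension $4n-4j$. One of these leaves has complex dimension $2n-2j$.
\end{proof}

\subsection{Covers and terminalizations}

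\begin{proposition}\label{prop:leaves}
Let $g\colon Y\to X$ be a morphism of symplectic varieties, compatible with the symplectic forms. If $g$ is either quasi-\'etale, or projective and birational, then $I(Y)\subseteq I(X)$.
\end{proposition}

\begin{proof}
Let $Z$ be a leaf of $Y$. The morphism $g$ is Poisson, so the closure of $g(Z)$ is an integral Poisson subvariety, that is, the closure of a leaf. It remains to show that $g|_Z$ is generically finite. Only the birational case needs an argument, and we adapt the proof of \cite[Theorem~2.5]{Kal}.

Let $r\colon\widetilde Y\to Y$ be the canonical resolution, to which all vector fields lift, and let $\widetilde\sigma$ be the extension of the symplectic form. Let $\widetilde Z$ be a smooth dense open subset of a component of $r^{-1}(Z)$ dominating $Z$, chosen so that $\widetilde Z\to Z$ is smooth. We apply \cite[Lemma~2.9]{Kal} to the projective resolution $gr$ of $X$. It says that, after shrinking $\widetilde Z$, the form $\widetilde\sigma|_{\widetilde Z}$ is pulled back from the image of $\widetilde Z$ in $X$.

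Let $\xi$ be a tangent vector of $\widetilde Z$ killed by $d(gr)$. For a local function $f$ on $Y$, the lift $\widetilde H_f$ of its Hamiltonian vector field is tangent to $\widetilde Z$. Its contraction with $\widetilde\sigma$ equals $d(f\circ r)$, since this holds on a dense open set. Therefore
\[
df(dr(\xi))=\widetilde\sigma(\widetilde H_f,\xi)=0.
\]
As $f$ is arbitrary, $dr(\xi)=0$. So $dg$ is injective on the tangent space of $Z$ at a general point.
\end{proof}

\subsection{A criterion for irreducibility}

\begin{proposition}\label{prop:irred}
Let $Y$ be a projective symplectic variety of dimension $2n\ge4$ with $\pi_1(Y^{\reg})=1$. Suppose that $f\colon Y\to\IP^n$ is a surjective morphism whose general fiber is an abelian variety. Then $Y$ is IHS.
\end{proposition}

\begin{proof}
The variety $Y$ has no nontrivial connected quasi-\'etale cover. By the decomposition theorem \cite[Theorem~1.5]{HP}, it is itself a product of abelian, Calabi--Yau and IHS varieties. There is no abelian factor, so every factor has $H^1(\cO)=0$.

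Suppose that there are at least two factors, and group them as $Y=Y'\times Y''$. Then $f^*\cO(1)=L'\boxtimes L''$, with $L'$ and $L''$ globally generated. Since $f$ has connected fibers, it is the product of the contractions defined by $L'$ and $L''$. But $\IP^n$ is not a nontrivial product, so one of these contractions is constant, say the first. Then $Y'$ is a direct factor of an abelian variety, hence is abelian, a contradiction.

So there is only one factor. It has a nonzero reflexive $2$-form and dimension at least $4$, so it is not Calabi--Yau.
\end{proof}

\section{Relative Prym varieties}\label{sec:prym}

\subsection{The construction}
We follow \cite[Section~3]{ASF} and \cite[Section~2.2]{BCG}. Let $C$ be very ample. For an effective class $a$ on $S$ with $a\cdot D$ even, let $M(a)$ be the reduced moduli space of $D$-semistable pure one-dimensional sheaves $F$ with
\[
c_1(F)=a,\qquad\chi(F)=-\tfrac12a\cdot D.
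\]
It is projective, and its stable locus is smooth and symplectic of dimension $a^2+2$. Set $M=M(D)$.

On pure one-dimensional sheaves, the functor
\[
\tau F=\iota^*\mathcal Ext^1(F,\cO_S(-D))
\]
is an exact duality, compatible with flat families. It preserves $c_1$ and replaces $\chi(F)$ with $-\chi(F)-c_1(F)\cdot D$. It therefore induces a regular involution $\tau$ of each $M(a)$. On the stable locus of $M$ this involution is symplectic, being the composition of two antisymplectic ones. The Fitting support map $M\to|D|$ is equivariant, and $\tau L=\iota^*L^{-1}$ for a line bundle $L$ on a member of $|D|$. All fixed loci are given their reduced structure.

Let $U\subset|C|$ parametrize the curves with smooth preimage in $S$. The corresponding double covers are ramified, so the fibers of $M^\tau$ over $U$ are connected; see \cite[Section~2.2.2]{BCG}. Thus, over $U$, the fixed locus is the abelian scheme of Prym varieties, of relative dimension $n$.

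\begin{definition}
The \emph{relative Prym variety} $P=P_C$ is the normalization of the unique irreducible component of $M^\tau$ dominating $|C|$. We write $\nu\colon P\to M$ for the natural finite map, and $P^s$ for the preimage of the stable locus.
\end{definition}

The fixed locus of a symplectic involution of a manifold is smooth and symplectic. Hence $\nu$ embeds $P^s$, which is a symplectic manifold of dimension $2n$. The fibers over $U$ are Lagrangian.

\begin{lemma}\label{lem:linebundles}
Let $C_0\in|C|$, and let $L$ be a line bundle on $D_0=\pi^*C_0$ of degree zero on every component, with $\tau L\simeq L$. Then $[L]\in P^s$. In particular, $C_0\mapsto[\cO_{D_0}]$ is a section $|C|\to P^s$.
\end{lemma}

\begin{proof}
The proper nonzero pure quotients of $L$ are its restrictions to the divisors $0<D'<D_0$. An ample effective divisor is numerically connected, so $D'\cdot(D-D')>0$. Thus
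\[
\chi(L|_{D'})=-\tfrac12D'^2>-\tfrac12D'\cdot D,
\]
and $L$ is stable. Near $[L]$, the space $M$ is the relative Picard scheme of $|D|$, so the support map is smooth there. The induced map $M^\tau\to|C|$ between fixed loci is then smooth at $[L]$. So the component through $[L]$ dominates $|C|$.
\end{proof}

\subsection{Local models}\label{sec:local}
Let $F=\bigoplus_iF_i^{\oplus m_i}$ be a polystable sheaf in $M$, with the $F_i$ stable and distinct. Let $G=\Aut(F)$, and let $\mu\colon\Ext^1(F,F)\to\Ext^2(F,F)$ be the Yoneda square. The Kuranishi space of $F$ is $G$-equivariantly isomorphic to the germ of $\mu^{-1}(0)$, and there is a corresponding isomorphism of analytic germs
\begin{equation}\label{eq:local}
(M,[F])\simeq(\mu^{-1}(0)/\!\!/G,0).
\end{equation}
See \cite[Theorems~1.1(i) and~1.2, Section~4]{AS}. As noted there, this holds for every polystable pure one-dimensional sheaf.

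The map $\mu$ does not involve the $G$-invariant summand
\[
E_F=\bigoplus_i\Ext^1(F_i,F_i)\subseteq\Ext^1(F,F),
\]
so $E_F$ splits off as a direct factor of \eqref{eq:local}. Now $M$ has a finite stratification by \emph{type}, that is, by the collection of pairs $(m_i,c_1(F_i))$. The factor $E_F$ is the locus with stabilizer $G$, and so it is the germ of the stratum through $[F]$.

\section{Symplectic leaves of a relative Prym variety}\label{sec:leaves}

Suppose that $[F]\in M^\tau$. Then $\tau$ permutes the $F_i$ and acts on $E_F$. We set
\[
d(F)=\dim E_F^\tau.
\]
This is the dimension at $[F]$ of the fixed locus of $\tau$ in the stratum of $[F]$.

\subsection{Fixed loci in the strata}

\begin{lemma}\label{lem:lefschetz}
Let $[F]\in M(a)^\tau$ be stable. For some sign $\epsilon=\pm1$, we have
\[
\bigl|\dim\Ext^1(F,F)^\tau-\tfrac12(a^2+\epsilon\,a\cdot R)\bigr|\le2.
\]
\end{lemma}

\begin{proof}
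The derived dual of $\tau F$ is $\iota^*F(D)[-1]$. Hence
\[
\Ext^i(\tau F,F)=H^{i-1}(S,\mathcal G),\qquad\mathcal G=\iota^*F\otimes^{\mathbf L}F\otimes\pi^*\cO_T(C).
\]
Replace $F$ with a two-term locally free resolution. Exchanging the first two factors makes $\mathcal G$ a complex of $\iota$-linearized vector bundles. Up to sign, the induced involution of $\Ext^1(\tau F,F)$ is the transposition $e\mapsto\tau(e)$. Choose an isomorphism $\varphi\colon F\to\tau F$. Since $F$ is simple, $\tau(\varphi)=\pm\varphi$. So $\varphi$ identifies the involution of $H^0(S,\mathcal G)$ with $\pm d\tau$ acting on $\Ext^1(F,F)$.

The holomorphic Lefschetz formula \cite[Theorem~4.6]{AtS} gives
\[
\sum_i(-1)^i\operatorname{tr}\bigl(\iota\mid H^i(S,\mathcal G)\bigr)
=\int_R\frac{\operatorname{ch}(\mathcal G_+-\mathcal G_-)\operatorname{td}(R)}{1+e^{-c_1(N_{R/S})}},
\]
where $\mathcal G_\pm$ are the eigencomplexes of $\mathcal G|_R$. In the $K$-theory of $R$, their difference is $(\operatorname{Sym}^2-\Lambda^2)[F|_R]\otimes\cO_R(D)$. The Adams operation $\operatorname{Sym}^2-\Lambda^2$ preserves the rank and doubles $c_1$. So this class has rank $0$ and total degree $2a\cdot R$, and the integral equals $a\cdot R$.

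The spaces $\Ext^0(F,F)$ and $\Ext^2(F,F)$ are one-dimensional. Therefore the trace of $d\tau$ differs from $\pm a\cdot R$ by at most $2$. The lemma follows, as $\dim\Ext^1(F,F)=a^2+2$.
\end{proof}

\begin{proposition}\label{prop:few}
Fix $\lambda>0$. There are a finite set $\mathcal A\subset\Pic(S)$ and a constant $e_0$ with the following property. If $C$ is large, $[F]\in M^\tau$ and $2n-d(F)\le\lambda N$, then
\begin{equation}\label{eq:codim}
2n-d(F)=a\cdot D+\eta\,R\cdot D+e
\end{equation}
for some $a\in\mathcal A$, some $\eta\in\{0,1\}$ and some integer $e$ with $|e|\le e_0$. If $F$ is not stable, then $a$ can be taken effective and nonzero.
\end{proposition}

\begin{proof}
Write $F=\bigoplus_{i=0}^kF_i^{\oplus m_i}$, and set $a_i=c_1(F_i)$ and $x_i=a_i\cdot D/N$. Order the summands so that $x_0$ is the largest of the $x_i$. We have $\sum m_ix_i=N$, and $a_i^2\le x_i^2$ by the Hodge index theorem. Fix a norm on $\Pic(S)_\IR$. The classes $D/N$ lie in a compact subset of the ample cone. By Kleiman's criterion, there is a $c_0>0$ such that
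\begin{equation}\label{eq:kleiman}
a\cdot D\ge c_0\|a\|N\quad\text{for every effective class }a.
\end{equation}
In particular $x_i\ge c_0\|a_i\|$, and the $x_i$ are bounded away from zero.

Two summands exchanged by $\tau$ have the same class $a_i$, and together contribute $a_i^2+2$ to $d(F)$. The contribution of a summand fixed by $\tau$ is given by Lemma~\ref{lem:lefschetz}. Hence, for a constant $\kappa$,
\[
d(F)\le\sum_i\bigl(\tfrac12x_i^2+\kappa x_i\bigr)\le\bigl(\tfrac12x_0+\kappa\bigr)N.
\]
Since $2n\ge N^2/2$, the hypothesis implies
\[
N-x_0\le2\lambda+2\kappa.
\]
For large $C$, this gives $x_0>N/2$. It follows that $m_0=1$ and $\tau F_0\simeq F_0$. Moreover,
\[
\sum_{i\ge1}m_i\|a_i\|\le(2\lambda+2\kappa)/c_0.
\]
So $a=\sum_{i\ge1}m_ia_i$ lies in a fixed finite set, and the summands with $i\ge1$ contribute $O(1)$ to $d(F)$. Applying Lemma~\ref{lem:lefschetz} to $F_0$, whose class is $D-a$, we obtain
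\[
d(F)=\tfrac12(D^2+\epsilon\,D\cdot R)-a\cdot D+O(1).
\]
As $2n=\frac12(D^2+D\cdot R)$, this is \eqref{eq:codim} with $\eta=(1-\epsilon)/2$. Finally, $a=0$ only if $F=F_0$.
\end{proof}

\begin{corollary}\label{cor:symplectic}
There is a $c>0$ such that, for large $C$, the locus $P\setminus P^s$ has codimension at least $c\sqrt n$. In particular, $P$ is a terminal symplectic variety for large $C$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:few} with $\lambda=1$ to a sheaf $F$ that is not stable. Either $2n-d(F)>N$, or $2n-d(F)\ge c_0\|a\|N-e_0$ with $a\ne0$, by \eqref{eq:kleiman}. This bounds the dimension of $M^\tau$ in each nonstable stratum. Once the codimension is at least $4$, the variety $P$ is symplectic and terminal.
\end{proof}

The fact that $P$ is symplectic is also proved in \cite[Proposition~1.1]{BCG}.

\subsection{Dimensions of the leaves}

\begin{lemma}\label{lem:leafdim}
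For large $C$, every leaf $Z$ of $P$ has dimension $d(F)$ for some $[F]\in M^\tau$.
\end{lemma}

\begin{proof}
Choose $z\in Z$ general, so that $\nu$ maps a neighborhood of $z$ in $Z$ into a single stratum of $M$. Put $[F]=\nu(z)$. Since $\nu$ is finite, $\dim Z\le d(F)$.

Conversely, let $e\in E_F^\tau$. As $E_F$ is a direct factor of \eqref{eq:local}, there is a local vector field on $M$ with value $e$ at $[F]$. After averaging, we may assume that it is $\tau$-invariant. It is then tangent to $M^\tau$ and to each of its irreducible components, and it lifts to the normalization $P$ by \cite{Sei}. The lift is tangent to $Z$. Hence $e\in d\nu(T_zZ)$, which gives $\dim Z\ge d(F)$.
\end{proof}

\begin{corollary}\label{cor:few}
For every $\lambda>0$, there is an $m$ such that $I(P_C)\cap[0,\lambda\sqrt n]$ has at most $m$ elements for large $C$.
\end{corollary}

\begin{proof}
Combine Lemma~\ref{lem:leafdim} with Proposition~\ref{prop:few} for the constant $2\lambda$. For a given $C$, the right-hand side of \eqref{eq:codim} takes at most $2|\mathcal A|(2e_0+1)$ values.
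\end{proof}

\section{Singularities over reducible curves}\label{sec:sing}

\subsection{Gluing sheaves}

\begin{definition}
A \emph{splitting} of $C$ is a triple $(C_1,C_2,Z)$ with the following properties.
\begin{itemize}
\item The curves $C_1,C_2\subset T$ are nonempty, $C_1+C_2\in|C|$, and $C_1+C_2+B$ is reduced with only nodes as singularities.
\item Writing $D_i=\pi^*C_i$, the set $Z\subset D_1\cap D_2$ contains exactly one point of each $\iota$-orbit.
\end{itemize}
We put $j=C_1\cdot C_2$, so that $D_1\cap D_2=Z\sqcup\iota Z$ has $2j$ points. The splitting is \emph{smooth} if $C_1$ and $C_2$ are smooth and very ample, and $j\ge2$.
\end{definition}

In a smooth splitting, the curves $D_1$ and $D_2$ are smooth and connected.

Given any splitting and $z\in\IC^Z$, let $L_z\subset\cO_{D_1}\oplus\cO_{D_2}$ be the sheaf of pairs $(s_1,s_2)$ satisfying
\begin{equation}\label{eq:glue}
s_2(p)=z_ps_1(p),\qquad s_1(\iota p)=z_ps_2(\iota p)\qquad(p\in Z).
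\end{equation}
These conditions are independent for every $z$, so the family is flat over $\IC^Z$. Note that $L_{-z}\simeq L_z$. If no $z_p$ vanishes, then $L_z$ is the line bundle with gluing factors $z_p$ at $p$ and $z_p^{-1}$ at $\iota p$. It is fixed by $\tau$, so it lies in $P^s$ by Lemma~\ref{lem:linebundles}. When all $z_p$ are equal to $t$, we write $L_t$.

\subsection{The local model}
The singularity below appears in \cite{MT} for a del Pezzo surface of degree $2$, and in \cite[Section~5]{ASF} for Enriques surfaces; see also \cite{SS}. We give a proof in our setting, and identify a generator of its local fundamental group.

\begin{proposition}\label{prop:model}
Let $(C_1,C_2,Z)$ be a smooth splitting.
\begin{enumerate}
\item The point $[L_0]$ has a unique preimage $x\in P$, and $(P,x)\simeq(V_j,0)$ as analytic germs.
\item For small $\varepsilon>0$, the loop $[L_t]$, with $t=\varepsilon e^{i\theta}$ and $0\le\theta\le\pi$, generates the local fundamental group $\IZ/2$ of $P^{\reg}$ at $x$.
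\end{enumerate}
\end{proposition}

\begin{proof}
We have $L_0=F_1\oplus F_2$, with $F_1=\cO_{D_1}(-\iota Z)$ and $F_2=\cO_{D_2}(-Z)$. Both summands are stable, with $\chi(F_i)=-\frac12D_i^2-j=-\frac12D_i\cdot D$. So $L_0$ is polystable, and $[L_0]=\lim_{t\to0}[L_t]$ lies in $\nu(P)$. The supports of the $F_i$ are distinct and $\iota$-invariant, so $\tau F_i\simeq F_i$.

\emph{Step 1: the linear part of $\tau$.} Set $E=E_{L_0}$ and $W=\Ext^1(F_1,F_2)$, so that $\dim W=2j$ and $\Ext^1(L_0,L_0)=E\oplus W\oplus W^*$. The local model \eqref{eq:local} is $E\times\Theta$, where
\[
\Theta=\{w\otimes u\in W\otimes W^*\mid\langle w,u\rangle=0\}.
\]
Its coordinate ring is generated by the coordinates on $E$ and the entries $w_\alpha u_\beta$. We grade it by giving all these generators degree $1$.

The functor $\tau$, together with isomorphisms $\tau F_i\simeq F_i$, induces an automorphism of the deformation functor of $L_0$. This lifts to an automorphism of the formal Kuranishi space, compatible with the involution of $M$. Since $\tau$ is contravariant, the differential of the lift preserves $E$ and exchanges $W$ and $W^*$, say through isomorphisms $\phi\colon W\to W^*$ and $\psi\colon W^*\to W$. An invariant monomial of degree at least $3$ on $\Ext^1(L_0,L_0)$ is a product of at least two generators. Therefore the linear part $\tau_0$ of $\tau$, acting on the Zariski tangent space of $E\times\Theta$, preserves $E$ and acts on the quotient by
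\begin{equation}\label{eq:linear}
w\otimes u\longmapsto\psi(u)\otimes\phi(w).
\end{equation}

\emph{Step 2: linearization.} Regard $\tau$ and $\tau_0$ as involutions of the completed coordinate ring of $E\times\Theta$. The automorphism $h=\tau\tau_0$ has trivial linear part, so $s=\exp(\frac12\log h)$ is defined. From $\tau_0h\tau_0=h^{-1}$ we get $\tau_0s\tau_0=s^{-1}$, and hence $s\tau_0s^{-1}=s^2\tau_0=\tau$. Choosing a $\tau_0$-invariant complement to $E$, we conclude that $M^\tau$ is formally isomorphic at $[L_0]$ to $E^\tau\times\Theta^{\tau_0}$.

\emph{Step 3: the fixed locus.} Near $[F_i]$, the fixed locus in $M(D_i)$ is smooth over $|C_i|$, and its fibers are torsors under Prym varieties. Thus
\[
\dim E^\tau=2n(C_1)+2n(C_2)=2n-2j.
\]
Since $[L_0]\in\nu(P)$, we must have $\dim\Theta^{\tau_0}\ge2j$. On the other hand, if $w\otimes u\ne0$ is fixed by \eqref{eq:linear}, then $u$ is proportional to $\phi(w)$. So $\Theta^{\tau_0}$ is contained in the Veronese cone
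\[
\{w\otimes\phi(w)\mid w\in W\}\simeq W/\pm1.
\]
This cone is irreducible of dimension $2j$, so the inclusion is an equality. By Artin approximation \cite{Art}, the germ of $M^\tau$ at $[L_0]$ is analytically isomorphic to $(V_j,0)$. It is normal, and (1) follows.

\emph{Step 4: the loop.} The map $t\mapsto[L_t]$ has the form $\gamma(t^2)$ for a holomorphic arc $\gamma$ in $P$. Suppose that the loop is trivial. Then $\gamma$ lifts to the double cover $\IC^{2n}\to V_j$. So every formal function vanishing on $\Sing P$ has order at least $2$ along $\gamma$, that is, order at least $4$ in $t$. This applies to the entries $w_\alpha u_\beta$, because $M$ and $M^\tau$ are smooth away from $E\times\{0\}$.

Near a point $p\in Z$, choose coordinates with $D_1=\{y_2=0\}$ and $D_2=\{y_1=0\}$. The sheaf $L_t$ is generated by $g_1=(1,t)$ and $g_2=(0,y_2)$, with relations
\[
y_2g_1=tg_2,\qquad y_1g_2=0.
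\]
So the Kodaira--Spencer class at $t=0$ has nonzero image in $\mathcal Ext^1(F_1,F_2)_p$, and its component in $W$ is nonzero. The same computation at $\iota p$ shows that its component in $W^*$ is nonzero. Hence some entry $w_\alpha u_\beta$ has order exactly $2$ in $t$, a contradiction.
\end{proof}

\section{Fundamental group of the regular locus}\label{sec:pi}

Throughout this section, $C$ is large.

\subsection{The universal quasi-\'etale cover}
As in \cite{MT,ASF,BCG}, we study $\pi_1(P^{\reg})$ through a smooth fiber. We do not need to decide whether this group is trivial.

\begin{proposition}\label{prop:pi}
The group $\pi_1(P^{\reg})$ is finite abelian, and it is generated by the fundamental group of a fiber over $U$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the fundamental group of the fiber over $C_0\in U$. The fundamental group of the abelian scheme over $U$ is $\Lambda\rtimes\pi_1(U)$, and it surjects onto $\pi_1(P^{\reg})$. By Lemma~\ref{lem:linebundles}, the zero section extends to a map $\IP^n\to P^{\reg}$, so $\pi_1(U)$ has trivial image. Hence $\pi_1(P^{\reg})$ is a quotient of the group of monodromy coinvariants of $\Lambda$.

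The representation $\Lambda_\IQ$ is a direct summand of $H_1(\pi^*C_0,\IQ)$. So it suffices to show that $H^1(\pi^*C_0,\IQ)$ has no nonzero invariants. By the global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{Del}, the invariants come from $H^1$ of the universal curve in $|C|\times S$. This is a $\IP^{n-1}$-bundle over $S$, so its $H^1$ vanishes.
\end{proof}

\begin{definition}
Let $\widetilde P\to P$ be the quasi-\'etale cover extending the universal cover of $P^{\reg}$. Let $Y_C\to\widetilde P$ be a projective $\IQ$-factorial terminalization.
\end{definition}

The terminalization exists by \cite[Corollary~1.4.3]{BCHM}. It is small, since $\widetilde P$ is terminal by Corollary~\ref{cor:symplectic}. Therefore it is an isomorphism over the $\IQ$-factorial locus of $\widetilde P$, which contains all smooth points and all quotient singularities.

\begin{proposition}\label{prop:Y}
The variety $Y_C$ is IHS, and the following hold.
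\begin{enumerate}
\item $\pi_1(Y_C^{\reg})=1$ and $b_2(Y_C)\ge24-\rho$.
\item $Y_C\to|C|\simeq\IP^n$ is a Lagrangian fibration with a section.
\item $I(Y_C)\subseteq I(P_C)$. In particular, $\Sing Y_C$ has codimension at least $c\sqrt n$.
\end{enumerate}
\end{proposition}

\begin{proof}
The universal cover of $P^{\reg}$ is a dense Zariski open subset of $Y_C^{\reg}$, which is thus simply connected. By Proposition~\ref{prop:pi}, the general fiber of $Y_C\to|C|$ is a connected \'etale cover of a Prym variety. The zero section lifts, because $\IP^n$ is simply connected. This proves (2), and $Y_C$ is IHS by Proposition~\ref{prop:irred}. Part (3) follows from Proposition~\ref{prop:leaves}, applied twice, and Corollary~\ref{cor:symplectic}.

For the Betti number we use the rational map $S^n\dashrightarrow P$ of \cite{ASF,BCG}. It sends $(p_1,\dots,p_n)$ to the line bundle $\cO(\sum_i(p_i-\iota p_i))$ on the unique member of $\pi^*|C|$ through the $p_i$. It is dominant, since the Abel--Prym curve generates the Prym variety. As $P$ has rational singularities, the Hodge structure $H^2(P,\IQ)$ embeds into that of a resolution, hence into that of a smooth blowup of $S^n$. The latter is a direct sum of a space of Hodge classes and copies of the transcendental part of $H^2(S,\IQ)$, which is simple of dimension $22-\rho$. The class of the symplectic form lies in $H^2(P,\IC)$ by \cite[Lemma~2.7]{Kal}, so $H^2(P,\IQ)$ contains one such copy. It also contains an ample class and the pullback of the hyperplane class of $|C|$. So $b_2(P)\ge24-\rho$. Finally, $H^2(P,\IQ)$ is pure, so it injects into $H^2(Y_C,\IQ)$.
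\end{proof}

\subsection{Singularities that survive in the cover}
The cover $\widetilde P\to P$ could be smooth above the points of Proposition~\ref{prop:model}. We show that this does not happen when the class of $C_1$ is twice a very ample class.

For any splitting, let $\ell(C_1,C_2,Z)$ be the class of the loop $[L_t]$, with $t=e^{i\theta}$ and $0\le\theta\le\pi$, in the abelian group $\pi_1(P^{\reg})$.

\begin{lemma}\label{lem:loop}
Suppose that the classes of $C_1$ and $C_2$ are very ample and that $j\ge2$. Then $\ell(C_1,C_2,Z)$ is killed by $2$, and it depends only on the class of $C_1$.
\end{lemma}

\begin{proof}
First suppose that the splitting is smooth. Formula \eqref{eq:glue} defines a map from the torus $(\IC^*)^Z/\pm1$ to $P^s$. Let $e_p$ be the loop along which $z_p$ runs once around the unit circle, while the other coordinates equal $1$. In the fundamental group of the torus, our loop is $\frac12\sum_pe_p$. Replacing $p$ with $\iota p$ in $Z$ changes the sign of $e_p$ in this sum.

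Consider $L_z$ with $z_p=0$ and all other coordinates equal to $1$. Its largest subsheaf supported on $D_i$ has Euler characteristic
\[
-\tfrac12D_i^2-(2j-1)<-\tfrac12D_i^2-j=-\tfrac12D_i\cdot D.
\]
So $L_z$ is stable. The disc $|z_p|\le1$ therefore maps to $P^s$, and $e_p$ is trivial in $\pi_1(P^{\reg})$. It follows that $\ell(C_1,C_2,Z)$ is killed by $2$ and is independent of $Z$.

In general, the pairs $(C_1,C_2)$ underlying a splitting form a connected open subset of $|C_1|\times|C_2|$, whose general point gives smooth splittings. The choices of $Z$ form a finite covering space of it, on which $\ell$ is locally constant. The lemma follows.
\end{proof}

We accordingly write $\ell(C_1)$ for this element.

\begin{proposition}\label{prop:survive}
Fix a very ample class $A$ on $T$. For large $C$, we have
\[
2A\cdot(C-2A)\in J(Y_C).
\]
\end{proposition}

\begin{proof}
For large $C$, Lemma~\ref{lem:loop} applies to the classes $A$ and $2A$. We claim that $\ell(2A)=2\ell(A)$.

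Choose general curves $A',A''\in|A|$ and $C_0\in|C-2A|$, with preimages $D',D'',D_0$ in $S$. Choose sets $Z',Z'',Z_0$ of representatives for the $\iota$-orbits in $D'\cap D_0$, $D''\cap D_0$ and $D'\cap D''$, respectively. Let $H$ be the algebraic group of $\tau$-fixed line bundles on $D'\cup D''\cup D_0$ that are trivial on each component. It maps to $P^s$ by Lemma~\ref{lem:linebundles}. The three splittings
\[
(A'+A'',\,C_0,\,Z'\cup Z''),\quad(A',\,A''+C_0,\,Z'\cup Z_0),\quad(A'',\,A'+C_0,\,Z''\cup Z_0)
\]
define loops in $H$ based at the identity. At each point of $D'\cap D''$, the gluing factors of the last two loops are inverse to each other. Hence the first loop is the pointwise tensor product of the other two. In a topological group, the pointwise product of loops represents the sum of their classes, which proves the claim.

By Lemma~\ref{lem:loop}, we get $\ell(2A)=0$. Now take a smooth splitting with $C_1\in|2A|$, so that $j=2A\cdot(C-2A)$, and let $x\in P$ be as in Proposition~\ref{prop:model}. The local fundamental group at $x$ has trivial image in $\pi_1(P^{\reg})$. So $\widetilde P\to P$ is a trivial covering near $x$, and $\widetilde P$ has a germ isomorphic to $(V_j,0)$. The morphism $Y_C\to\widetilde P$ is an isomorphism over this germ.
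\end{proof}

\section{Deformation types}\label{sec:types}

\subsection{Recovering the linear system}

\begin{proposition}\label{prop:fibres}
There is an integer $m_0$ such that, for any $n$ and any set $J$, at most $m_0$ large classes $C$ satisfy $n(C)=n$ and $J(Y_C)=J$.
\end{proposition}

\begin{proof}
Choose very ample classes $A_1,\dots,A_\rho$ forming a basis of $\Pic(T)_\IQ$, and put $j_i(C)=2A_i\cdot(C-2A_i)$. The numbers $j_1(C),\dots,j_\rho(C)$ determine $C$. There is a $\lambda$ such that $0\le j_i(C)\le\lambda\sqrt n$ for all $i$ and all large $C$. By Proposition~\ref{prop:survive}, Lemma~\ref{lem:JI} and Proposition~\ref{prop:Y}(3),
\[
\{j_1(C),\dots,j_\rho(C)\}\subseteq J(Y_C)\cap[0,\lambda\sqrt n]\subseteq I(P_C)\cap[0,\lambda\sqrt n].
\]
By Corollary~\ref{cor:few}, the last set has at most $m$ elements. The middle set depends only on $n$ and $J$. So there are at most $m^\rho$ possibilities for $C$.
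\end{proof}

Since $J(Y_C)$ is invariant under homeomorphisms and deformations, this proves Theorem~\ref{thm:fibres}.

\subsection{Counting linear systems of a given dimension}
The next lemma is a standard application of Gauss sums.

\begin{lemma}\label{lem:count}
Suppose that $\rho\ge7$ and that $\cK$ has nonempty interior. There is a $c>0$ such that, for all sufficiently large $n$, at least $cn^{(\rho-2)/2}$ classes $C\in\cK\cap\Pic(T)$ satisfy $n(C)=n$.
\end{lemma}

\begin{proof}
The surface $T$ is obtained from a Hirzebruch surface by $s=\rho-2\ge5$ blowups. So $\Pic(T)$ has a basis $f_1,f_2,e_1,\dots,e_s$, with $f_2$ the class of a fiber, such that
\[
f_1\cdot f_2=1,\qquad e_i^2=-1,\qquad K_T=-2f_1-2f_2+\textstyle\sum_ie_i,
\]
and all other products vanish. For $C=(u-1)f_1+(v-1)f_2-\sum y_ie_i$, the equation $n(C)=n$ becomes
\begin{equation}\label{eq:quadric}
uv=n+1+\sum_{i=1}^s\frac{y_i(y_i+1)}2.
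\end{equation}

Choose $\omega=\alpha f_1+\beta f_2-\sum\eta_ie_i$ in the interior of $\cK$ with $\omega^2=2$. Then $\alpha=\omega\cdot f_2>0$ and $\alpha\beta=1+\frac12\sum\eta_i^2$. For a small $\delta>0$, we consider integers
\[
u\in\sqrt n\,[\alpha-\delta,\alpha+\delta],\qquad y_i\in\Delta_i=\IZ\cap\sqrt n\,[\eta_i-\delta,\eta_i+\delta].
\]
Suppose that $u$ divides the right-hand side of \eqref{eq:quadric}, and let $v$ be the quotient. Then $C/\sqrt n=\omega+O(\delta)+o(1)$ as $n\to\infty$. We fix $\delta$ so small that all these classes lie in $\cK$ for large $n$.

For a given odd $u$, the number of $y\in\prod\Delta_i$ satisfying the divisibility condition is
\[
\frac1u\sum_{q\mid u}\ \sum_{h\in(\IZ/q)^\times}\mathbf e\Bigl(\frac{h(n+1)}q\Bigr)\prod_{i=1}^s\ \sum_{y_i\in\Delta_i}\mathbf e\Bigl(\frac hq\cdot\frac{y_i(y_i+1)}2\Bigr),
\]
where $\mathbf e(x)=\exp(2\pi\sqrt{-1}\,x)$. The term $q=1$ equals $u^{-1}\prod|\Delta_i|$. For $q>1$, a complete quadratic Gauss sum modulo $q$ has absolute value $\sqrt q$. By the completion method \cite[Section~12.2]{IK}, its sum over any interval of length at most $q$ is $O(\sqrt q\log q)$. As $q\le u=O(|\Delta_i|)$, each inner sum is $O(|\Delta_i|q^{-1/2}\log q)$.

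If all prime factors of $u$ exceed $Q\ge2$, the terms with $q>1$ therefore contribute
\[
u^{-1}\prod_i|\Delta_i|\cdot O\Bigl(\sum_{q>Q}q^{1-s/2}(\log q)^s\Bigr),
\]
with an implied constant independent of $n$, $u$ and $Q$. The series converges since $s\ge5$. Fix $Q$ so large that this error is at most half of the main term. Each such $u$ then yields at least a constant times $n^{(s-1)/2}$ classes. The integers without prime factors up to $Q$ form a nonempty union of arithmetic progressions, so the number of admissible $u$ is at least a constant times $\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:precise}]
Take $(S,\iota)$ as in Section~\ref{sec:notation} with $\rho=24-b$, so that $7\le\rho\le20$, and choose $\cK$ with nonempty interior. For sufficiently large $n$, Lemma~\ref{lem:count} gives at least $cn^{(22-b)/2}$ classes $C\in\cK$ with $n(C)=n$, and all of them are large. By Proposition~\ref{prop:Y}, the varieties $Y_C$ have the properties required in Theorem~\ref{thm:precise}. By Proposition~\ref{prop:fibres}, the invariant $J(Y_C)$ takes at least $(c/m_0)\,n^{(22-b)/2}$ distinct values on them. Varieties with distinct values are neither homeomorphic nor deformation equivalent. The case $b=4$ is Theorem~\ref{thm:main}.
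\end{proof}

\end{document}
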